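\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\1{\mathbf 1}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\vv{\mathop{\rm Var}\nolimits}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\allowdisplaybreaks

\begin{document}

\title[Concentration at logarithmic mixing rates]
{Concentration inequalities for uniformly mixing time series with logarithmic mixing rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
The known extensions of the inequalities of McDiarmid and Talagrand to $\phi$-mixing sequences require summable mixing coefficients. We show that a logarithmic decay is enough. Talagrand's convex distance inequality and the transport inequality of Marton and Samson hold, with constants independent of the sample size, when $\phi_r=O((\log r)^{-a})$ for some $a>4$. McDiarmid's inequality holds for all stationary sequences with such a rate if and only if $a>1/2$. Chains with non-summable variations and Bernoulli shifts are given as examples. The proofs combine a bisection of the sample with coupling arguments.
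\end{abstract}

\section{Introduction}
We ask how fast a time series must mix in order to have the concentration properties of an independent sequence. Let $X=(X_1,\ldots,X_n)$ take its values in $\mathcal X^n$. Let $F$ be a function which varies by at most $c_i$ when its $i$-th argument is changed, and put $|c|^2=\sum c_i^2$. For independent $X_i$, McDiarmid \cite{McD} gives
\begin{equation}\label{mcd}
\P\big(F(X)-\E F(X)>K|c|\sqrt x\big)\le e^{-x}\quad\mbox{for all}\quad x\ge0,
\end{equation}
with $K^2=1/2$. Talagrand \cite{Tal} proved a stronger property, in terms of the convex distance $d_T$ to a set $A\subset\mathcal X^n$:
\begin{equation}\label{tal}
\P(X\in A)\,\P(d_T(X,A)>t)\le e^{-t^2/(2K^2)}\quad\mbox{for all}\quad t\ge0,
\end{equation}
with $K^2=2$. These inequalities are useful because $K$ does not depend on $n$.\\

Outside the Markov framework, the reference setting for their extension is uniform mixing, measured by the coefficients $\phi_r$ of Ibragimov \cite{Ib62}. Building on the coupling method of Marton \cite{Ma96}, Samson \cite{Sam} proved a transport inequality which implies \eqref{tal} and Bernstein's inequality, under the condition $\sum\sqrt{\phi_r}<\infty$. Inequality \eqref{mcd} holds when $\sum\phi_r<\infty$, see Rio \cite{Rio} and Kontorovich and Ramanan \cite{KR}. Related results are due to Marton \cite{Ma03}, Chazottes {\it et al.} \cite{CCKR} and Paulin \cite{Pau}. In these works $K$ is controlled by the norm of a triangular matrix of coupling coefficients, and bounding this norm through $(\phi_r)$ requires at least summability.\\

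Slower rates have been reached for partial sums. Peligrad {\it et al.} \cite{PUW} give a Hoeffding inequality which applies when $\sum\phi_r/\sqrt r<\infty$. Wintenberger \cite{Win} gives a Bernstein inequality for a larger class of processes, whose weak dependence coefficients are $o(1/r)$. Its linear term contains a block length that grows when the variance is small. For general Lipschitz or convex functions, we know of no inequality with a constant independent of $n$ under a non-summable bound on $(\phi_r)$.\\

We prove that summability can be replaced by a logarithmic decay. In Section \ref{sT} we obtain the transport inequality, hence \eqref{tal} and Bernstein's inequality without any loss in the linear term, under the condition
\begin{equation}\label{T}\tag{T}
\sum_{r\ge1}\frac{\big(\phi_r\log(e/\phi_r)\big)^{1/4}}{r}<\infty .
\end{equation}
It is satisfied when $\phi_r=O((\log r)^{-a})$ with $a>4$, whereas Samson's condition forces $\phi_r=o(r^{-2})$. Section \ref{sex} applies this result to chains with infinite memory whose variations are not summable. In Section \ref{sG} we obtain \eqref{mcd} for stationary sequences under the condition
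\begin{equation}\label{G}\tag{G}
\sum_{r\ge2}\frac{\phi_r\sqrt{\log(e/\phi_r)}}{r\sqrt{\log r}}<\infty ,
\end{equation}
which is satisfied for $a>1/2$. We also show that \eqref{mcd} can fail for $a=1/2$. The critical exponent for McDiarmid's inequality is therefore $1/2$.\\

Instead of revealing the variables one at a time, we cut the sample in two and bound the loss at each scale. Ibragimov \cite{Ib75} treated the variance of sums in this way, and the averaging over the position of the cut is borrowed from proofs of spectral gaps, see \cite{BCC}. Two further ingredients are needed. The first is Lemma \ref{lazy}: at a small extra cost, a transport inequality is achieved by a coupling which seldom moves at all, and thus seldom disturbs the future. The second is Lemma \ref{bessel}: the influences of the past on different scales of the future add up in $\ell^2$. This is the origin of the exponent $1/2$. All the proofs are in Section \ref{pf}.

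\section{Preliminaries: mixing coefficients and coupling costs}\label{prel}
Throughout, $(X_t)_{t\in\Z}$ takes its values in a Polish space $\mathcal X$, $\mathcal M_s=\sigma(X_t;t\le s)$, and $P$ is the law of $X=(X_1,\ldots,X_n)$. We write $QF=\int F\,dQ$, and $|\cdot|$ is the Euclidean norm. The total variation distance is $\|Q-R\|=\sup_A|Q(A)-R(A)|$ and the relative entropy is $H(Q|P)$.

\subsection{Uniform mixing}
\begin{dfn}
For $r\ge1$, let $\phi_r$ be the supremum of $|\P(B\,|\,A)-\P(B)|$ over $s\in\Z$, $A\in\mathcal M_s$ with $\P(A)>0$, and $B\in\sigma(X_t;t\ge s+r)$.
\end{dfn}
Equivalently, the conditional law of $(X_t)_{t\ge s+r}$ given $\mathcal M_s$ is a.s.\ within $\phi_r$ of its law in total variation. In all our statements $(\phi_r)$ may be replaced by a non-increasing majorant with values in $[0,1]$. The constants then depend on this majorant only.

\subsection{Marton's coupling distance}
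For $y,z\in\mathcal X^n$ let $\Delta(y,z)=(\1_{y_i\ne z_i})_{1\le i\le n}$. A {\it weight} is a measurable map $\alpha:\mathcal X^n\to\R_+^n$, and $\|\alpha\|_Q^2=\int|\alpha|^2dQ$.
\begin{dfn}
For two laws $Q,R$ on $\mathcal X^n$, let
$$
T_\alpha(Q,R)=\inf\E[\alpha(Y)\cdot\Delta(Y,Z)],\qquad d_2(Q,R)=\sup_{\|\alpha\|_Q\le1}T_\alpha(Q,R),
$$
where the infimum runs over the couplings of $Y\sim Q$ and $Z\sim R$.
\end{dfn}
The link with deviations is the following. If $F$ is bounded and $F(y)-F(z)\le\alpha(y)\cdot\Delta(y,z)$ for all $y,z$, then
\begin{equation}\label{use}
QF-RF\le T_\alpha(Q,R)\le\|\alpha\|_Q\,d_2(Q,R).
\end{equation}
One applies this to $Q=P(\cdot\,|\,B)$, for which $H(Q|P)=\log(1/P(B))$. The convex distance is
$$
d_T(y,A)=\sup_{a\in\R_+^n,\ |a|\le1}\ \inf_{z\in A}a\cdot\Delta(y,z).
$$
For $c\in\R_+^n$, we call $F$ {\it $c$-Lipschitz} if $|F(y)-F(z)|\le c\cdot\Delta(y,z)$ for all $y,z$.

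\section{Deviation inequalities of Talagrand's type}\label{sT}
Stationarity is not assumed in this section.

\subsection{A transport inequality}
\begin{thm}\label{thT}
Under \eqref{T} there is a constant $K$, depending only on $(\phi_r)$, such that for all $n$ and all laws $Q,R$ on $\mathcal X^n$
\begin{equation}\label{tr}
d_2(Q,R)\le K\Big(\sqrt{H(Q|P)}+\sqrt{H(R|P)}\Big).
\end{equation}
\end{thm}
See Subsection \ref{pfT} for the proof. The choices $R=P$ and $Q=P$ give the two transport inequalities of \cite{Sam}.

\subsection{Consequences}
The following inequalities are derived in Subsection \ref{pfcor}.
\begin{cor}\label{cor}
Assume \eqref{T}. With the same constant $K$, for all $n\ge1$ and $x\ge0$:
\begin{enumerate}
\item Inequality \eqref{tal} holds for all Borel sets $A$.
\item If $\mathcal X=[0,1]$ and $F$ is convex and $1$-Lipschitz for the Euclidean norm, then
$$\P\big(|F(X)-\E F(X)|>K\sqrt x\big)\le2e^{-x}.$$
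\item If $|f|\le1$, $S=\sum_{i=1}^nf(X_i)$ and $v=\sum_{i=1}^n\E f^2(X_i)$, then
$$\P\big(S-\E S>K\sqrt{2vx}+K^2x\big)\le e^{-x}.$$
\item If $Z=\max_{f\in\mathcal F}\sum_{i=1}^nf(X_i)$, for a finite class $\mathcal F$ of functions with values in $[0,1]$, then
$$\P\big(Z-\E Z>K\sqrt{x\,\E Z}+K^2x\big)\le e^{-x}.$$
\end{enumerate}
\end{cor}

\subsection{Remarks on Theorem \ref{thT}}
Inequality (3) has the same form as Bernstein's inequality for independent variables. Its linear term does not deteriorate when $f$ depends on $n$ and its variance tends to $0$. The loss discussed in \cite[Section 3.3]{Win} is thus absent for all $\phi$-mixing sequences satisfying \eqref{T}. We do not treat the whole weakly dependent class of \cite{Win}.\\

Some logarithmic rate is needed: by Theorem \ref{thN} below, \eqref{tr} can fail when $\phi_r=O((\log r)^{-1/2})$. The critical exponent for \eqref{tr} therefore lies in $[1/2,4]$. We have not determined it.

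\section{Examples}\label{sex}
Slow uniform mixing arises naturally for chains with infinite memory.

\subsection{The mixing rate of a chain with infinite memory}
Let $(X_t)$ be stationary with transition kernel $g(\cdot\,|\,x)$, where $x=(x_{-1},x_{-2},\ldots)$. Assume that $H(g(\cdot|x)\,|\,g(\cdot|x'))\le v_k$ whenever $x_{-i}=x'_{-i}$ for $1\le i\le k$, and put $\tau_\ell=(\sum_{k\ge\ell}v_k)^{1/2}$ for $\ell\ge0$.
\begin{prop}\label{chain}
If $\tau_0<\infty$ and $\theta=\min(\tau_0,1-e^{-\tau_0^2}/2)$, then
$$
\phi_r\le\frac{\tau_\ell}{1-\theta}+\theta^{\ell+1}\qquad\mbox{with}\quad\ell=\lfloor\sqrt{r-1}\rfloor .
$$
\end{prop}
The proof, in Subsection \ref{pfchain}, is a simple block coupling in the spirit of \cite{GT}.

\subsection{Chains with non-summable variations}\label{var}
Let $\mathcal X$ be finite and $\inf g>0$. Let ${\rm var}_k$ be the supremum of $|g(a|x)-g(a|x')|$ over the letters $a$ and the pasts $x,x'$ which share their last $k$ symbols. Bounding the entropy by the $\chi^2$ divergence, we may take $v_k=C\,{\rm var}_k^2$. Hence
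\begin{equation}\label{varb}
{\rm var}_k=O\big(k^{-1/2}(\log k)^{-b}\big),\quad b>1/2,
\end{equation}
implies $\phi_r=O((\log r)^{1/2-b})$. Theorem \ref{thT} applies when $b>9/2$, and in particular when ${\rm var}_k=O(k^{-a})$ for some $a>1/2$.\\

For these chains, \eqref{mcd} is known under summable variations or under a contraction condition, see Chazottes {\it et al.} \cite{CGT} and Alquier and Doukhan \cite{AD}. For non-summable variations, Gallesco and Takahashi \cite{GT} give a Hoeffding inequality for sums. The exponent $1/2$ cannot be lowered. Indeed, for each $a<1/2$, Berger {\it et al.} \cite{BHS} construct a kernel with $\inf g>0$ and ${\rm var}_k=O(k^{-a})$ which has several stationary laws, and a mixture of two of them is not concentrated.\\

For instance, consider the binary autoregression
$$
\P(X_t=1\,|\,\mathcal M_{t-1})=\Big(1+\exp\Big(-\beta_0-\sum_{k\ge1}\beta_kX_{t-k}\Big)\Big)^{-1}.
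$$
It satisfies all the inequalities of Corollary \ref{cor} when $\beta_k=O(k^{-3/2-\varepsilon})$ for some $\varepsilon>0$. No smallness condition on the $\beta_k$ is needed.

\section{The critical rate for bounded differences}\label{sG}
We now assume that $(X_t)$ is strictly stationary, and we restrict ourselves to constant weights.

\subsection{A deviation inequality of McDiarmid's type}
\begin{thm}\label{thG}
Under \eqref{G} there is a constant $K$, depending only on $(\phi_r)$, such that for all $n$, all $c\in\R_+^n$ and all laws $Q$ on $\mathcal X^n$
$$
T_c(Q,P)\le K|c|\sqrt{H(Q|P)}.
$$
In particular \eqref{mcd} holds for all measurable $c$-Lipschitz functions $F$.
\end{thm}
The proof is in Subsection \ref{pfG}.

\subsection{Optimality of the exponent}
\begin{thm}\label{thN}
There is a bounded stationary real sequence such that
$$
\phi_r=O\big((\log r)^{-1/2}(\log\log r)^{-1}\big)\quad\mbox{and}\quad n^{-1}\vv(X_1+\cdots+X_n)\to\infty .
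$$
For this sequence, neither \eqref{mcd} nor \eqref{tr} holds with $K$ independent of $n$.
\end{thm}
The construction is in Subsection \ref{pfN}, and its role here is only to locate the threshold. It is a truncated autoregression, suggested by the existence of absolutely regular Gaussian sequences with unbounded spectral density, see \cite{IR}.\\

Thus \eqref{mcd} holds for all stationary sequences with $\phi_r=O((\log r)^{-a})$ if and only if $a>1/2$. On the finer scale $(\log r)^{-1/2}(\log\log r)^{-\gamma}$, it holds for $\gamma>3/2$ and can fail for $\gamma\le1$. The range $1<\gamma\le3/2$ is left open.

\subsection{Chains and Bernoulli shifts}
The chains of Subsection \ref{var} satisfy \eqref{G} when $b>1$ in \eqref{varb}.\\

Theorem \ref{thG} also covers processes which need not be mixing. Let $(\xi_t)$ be stationary and satisfy \eqref{G}. Let $X_t=\Psi(\xi_t,\xi_{t-1},\ldots)$ take its values in a metric space $(\mathcal X,d)$, where
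$$
d(\Psi(x),\Psi(y))\le\sum_{j\ge0}a_j\1_{x_j\ne y_j},\qquad A=\sum_{j\ge0}a_j<\infty .
$$
If $|F(x)-F(y)|\le\sum c_id(x_i,y_i)$, then \eqref{mcd} holds with the constant $KA$. Indeed, as a function of $(\xi_t)$, $F(X)$ is Lipschitz with weights $\sum_ic_ia_{i-t}$, whose Euclidean norm is at most $A|c|$. It suffices to freeze the $\xi_t$ with $t<-T$ and to let $T\to\infty$.

\section{Proofs}\label{pf}
The letter $C$ denotes numerical constants, which may change from line to line.

\subsection{Reduction to a finite state space}
It is enough to prove the two transport inequalities for finite $\mathcal X$, with constants independent of $\mathcal X$. To see this, take measurable maps $q_m:\mathcal X\to\mathcal X$ with finite range such that $q_m(x)\to x$ for all $x$. Applying $q_m$ to each coordinate preserves stationarity, and increases neither the mixing coefficients nor the entropies. The images $Q_m,R_m$ converge weakly to $Q,R$, so any sequence of couplings of $Q_m$ and $R_m$ is tight.

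If $\alpha$ is bounded and continuous, the cost $\alpha(y)\cdot\Delta(y,z)$ is lower semicontinuous. Hence $T_\alpha(Q,R)\le\liminf T_\alpha(Q_m,R_m)$, while $\|\alpha\|_{Q_m}\to\|\alpha\|_Q$. General weights follow by density, because $|T_\alpha(Q,R)-T_{\alpha'}(Q,R)|\le\sqrt n\,\|\alpha-\alpha'\|_Q$.

\subsection{Proof of Theorem \ref{thT}}\label{pfT}
Let $\mathcal X$ be finite. Write $D=\sqrt{H(Q|P)}+\sqrt{H(R|P)}$, which we may assume finite. We start with two facts which go back to Marton \cite{Ma96}.

Let $(Y,Y')$ be an optimal coupling for $T_\alpha(Q,Q')$, and put $\alpha'(y')=\E(\alpha(Y)\,|\,Y'=y')$. Draw $Z$ given $Y'$, independently of $Y$, according to an optimal coupling for $T_{\alpha'}(Q',R)$. Since $\Delta(Y,Z)\le\Delta(Y,Y')+\Delta(Y',Z)$, we get
\begin{equation}\label{glue}
T_\alpha(Q,R)\le T_\alpha(Q,Q')+T_{\alpha'}(Q',R),\qquad\|\alpha_i'\|_{Q'}\le\|\alpha_i\|_Q\ \mbox{ for each }i.
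\end{equation}
In particular $d_2$ satisfies the triangle inequality.

Next, for every function $w\ge0$,
\begin{equation}\label{one}
\sum_yw(y)\,(Q(y)-R(y))_+\le\sqrt2\,D\,\|w\|_Q .
\end{equation}
Indeed, the left hand side is $T_w(Q,R)$ when $y$ is regarded as a single coordinate. For a single coordinate, $d_2(Q,P)$ and $d_2(P,Q)$ are at most $\sqrt{2H(Q|P)}$, by the Cauchy--Schwarz inequality and the bound $(1-u)^2/\max(1,u)\le2(u\log u-u+1)$. The triangle inequality gives \eqref{one}. Using a maximal coupling, we deduce that every law $P$ on $\mathcal X^n$ satisfies \eqref{tr} with the constant $\sqrt{2n}$.\\

The key lemma adds to the cost a penalty $b$, paid as soon as the two vectors differ.
\begin{lemma}\label{lazy}
Assume that $P$ satisfies \eqref{tr} with the constant $K$. For any weight $\alpha$, any function $b\ge0$ and any $\delta>0$, there is a coupling of $Y\sim Q$ and $Z\sim R$ such that
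$$
\E\big[\alpha(Y)\cdot\Delta(Y,Z)+b(Y)\1_{Y\ne Z}\big]\le D\,(K+\sqrt2\,\delta)\big(\|\alpha\|_Q+\|b\|_Q/\delta\big).
$$
\end{lemma}
\begin{proof}
By Kantorovich duality it suffices to bound $Qf-Rg$ when
$$
f(y)-g(z)\le\alpha(y)\cdot\Delta(y,z)+b(y)\1_{y\ne z}\quad\mbox{for all }y,z\in\mathcal X^n.
$$
In particular $f\le g$. We regularize $g$ by a variant of the infimal convolutions of \cite{GRST}:
$$
\tilde g(y)=\max_{\beta\in\R_+^n}\Big\{\min_{z'}\big[g(z')+\beta\cdot\Delta(y,z')\big]-\delta|\beta|\Big\}.
$$
The expression in braces is continuous in $\beta$ and at most $g(y)-\delta|\beta|$. So the maximum is attained at some $\beta(y)$, and
$$
v(y):=g(y)-\tilde g(y)\ge\delta|\beta(y)| .
$$
Put $u=\delta|\alpha|+b$. In the definition of $\tilde g(z)$, choose first $\beta=\beta(y)$ and then $\beta=\alpha(y)$. As $\Delta(z,z')\ge\Delta(y,z')-\Delta(y,z)$, this gives
\begin{align*}
\tilde g(y)-\tilde g(z)&\le\beta(y)\cdot\Delta(y,z),\\
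f(y)-u(y)-\tilde g(z)&\le\alpha(y)\cdot\Delta(y,z).
\end{align*}
Let $w=\min(u,v)$. Let $\tilde\alpha=\alpha$ on $\{u\le v\}$ and $\tilde\alpha=\beta$ on $\{v<u\}$, so that $|\tilde\alpha|\le u/\delta$ everywhere. Since $f-v\le\tilde g$, the last two inequalities show that
$$
f(y)-w(y)-\tilde g(z)\le\tilde\alpha(y)\cdot\Delta(y,z)\quad\mbox{for all }y,z.
$$
By \eqref{tr}, $Q(f-w)-R\tilde g\le KD\|u\|_Q/\delta$. Moreover $g\ge\tilde g+w$ and $0\le w\le u$. By \eqref{one} we conclude that
$$
Qf-Rg\le KD\|u\|_Q/\delta+Qw-Rw\le D(K+\sqrt2\,\delta)\|u\|_Q/\delta .\qedhere
$$
\end{proof}

Let $\omega(\theta)=\theta\log(e/\theta)$, which is increasing and concave on $[0,1]$.
\begin{lemma}\label{close}
If $P'$ and $P''$ both satisfy \eqref{tr} with the constant $K$, and $\|P'-P''\|\le\theta\le1/2$, then $d_2(P',P'')\le4K\sqrt{\omega(\theta)}$.
\end{lemma}
\begin{proof}
We may assume that $\theta=\|P'-P''\|>0$. Write $P'=(1-\theta)M+\theta A'$ and $P''=(1-\theta)M+\theta A''$, where $M,A',A''$ are probability measures. The entropies of $A'$ and $M$ relative to $P'$, and those of $A''$ and $M$ relative to $P''$, are at most $\log(1/\theta)$. Hence
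$$
d_2(A',A'')\le d_2(A',M)+d_2(M,A'')\le4K\sqrt{\log(1/\theta)}.
$$
Leaving the common part in place gives $T_\alpha(P',P'')\le\theta\,T_\alpha(A',A'')$. Finally $\|\alpha\|_{A'}\le\theta^{-1/2}\|\alpha\|_{P'}$.
\end{proof}

Let $\mathcal C_n$ be the class of laws on $\mathcal X^n$ with the following property. For all $s,r\ge1$, the conditional laws of the coordinates $s+r,\ldots,n$, given any two values of the first $s$ coordinates having positive probability, are within $2\phi_r$ in total variation. The law of $X$ belongs to $\mathcal C_n$. These classes are stable under conditioning on an initial segment, and under taking the marginal on an initial or a final segment. For a final segment, note that the new conditional laws are mixtures of the old ones.

Let $K_n$ be the smallest constant $\ge1$ for which \eqref{tr} holds on $\mathcal C_n$. We know that $K_n\le\sqrt{2n}$. Put $k=\lceil n^{1/4}\rceil$, and let $n\ge12$ be so large that $\phi_k\le1/4$. We claim that
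\begin{equation}\label{rec}
K_n\le(1+\sqrt{2\rho_n})^2\max_{m\le2n/3}K_m,\qquad\rho_n=4\sqrt{\omega(2\phi_k)}+4n^{-1/4}.
\end{equation}

Write $K=\max_{m\le2n/3}K_m$. Fix $P\in\mathcal C_n$, laws $Q,R$, and a weight with $\|\alpha\|_Q\le1$. There are at least $n/4$ integers $s$ in $[n/3,2n/3]$. For one of them the gap $G=(s,s+k]$ satisfies
$$
\sum_{i\in G}\|\alpha_i\|_Q^2\le4k/n.
$$
We cut the sample after $s$, and split $\alpha=(\alpha^-,\alpha^+)$ accordingly. Let $P^-,Q^-,R^-$ be the laws of the first part. Let $P_y,Q_y,R_y$ be the conditional laws of the second part, given that the first part equals $y$. Put
\begin{gather*}
h(y)=H(Q_y|P_y),\qquad h'(z)=H(R_z|P_z),\\
a(y)=\|\alpha^+(y,\cdot)\|_{Q_y},\qquad a_G(y)^2=\sum_{i\in G}\|\alpha_i(y,\cdot)\|^2_{Q_y}.
\end{gather*}

{\it The second part.} Fix $y,z$ with $Q^-(y)R^-(z)>0$. We apply \eqref{glue} along the path $Q_y,P_y,P_z,R_z$, starting from the weight $\alpha^+(y,\cdot)$. The first step costs at most $Ka(y)\sqrt{h(y)}$, and the last at most $Ka(y)\sqrt{h'(z)}$.

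The middle step costs nothing if $y=z$. Otherwise we couple the marginals of $P_y$ and $P_z$ on $(s+k,n]$ by Lemma \ref{close}, using the conditional expectation of the weight given these coordinates. We then draw the two gaps from their respective conditional laws. By the second part of \eqref{glue}, the gap costs at most $\sqrt k\,a_G(y)$. Altogether
\begin{gather*}
T_{\alpha^+(y,\cdot)}(Q_y,R_z)\le Ka(y)\big(\sqrt{h(y)}+\sqrt{h'(z)}\big)+b(y)\1_{y\ne z},\\
b=4K\sqrt{\omega(2\phi_k)}\,a+\sqrt k\,a_G .
\end{gather*}
By the choice of $s$, we have $\|b\|_{Q^-}\le4K\sqrt{\omega(2\phi_k)}+2k/\sqrt n\le K\rho_n$.

{\it The first part.} We couple $Q^-$ and $R^-$ by Lemma \ref{lazy}, with the weight $y\mapsto\int\alpha^-(y,\cdot)\,dQ_y$, the penalty $b$ and $\delta=K\sqrt{\rho_n}$. Given the outcome $(y,z)$, we couple $Q_y$ and $R_z$ optimally. This produces a coupling of $Q$ and $R$. Put
$$
D^-=\sqrt{H(Q^-|P^-)}+\sqrt{H(R^-|P^-)},\qquad D^+=\sqrt{Q^-h}+\sqrt{R^-h'}.
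$$
By Jensen's and the Cauchy--Schwarz inequalities,
$$
T_\alpha(Q,R)\le K(1+\sqrt{2\rho_n})\,D^-\big(\|\alpha^-\|_Q+\sqrt{\rho_n}\big)+KD^+\|\alpha^+\|_Q .
$$
The chain rule for the entropy and Minkowski's inequality give $(D^-)^2+(D^+)^2\le D^2$. Hence $D^-\|\alpha^-\|_Q+D^+\|\alpha^+\|_Q\le D$, and \eqref{rec} follows.\\

Finally let $n_j=\lceil(3/2)^j\rceil$ and $A_j=\max\{K_m;\,m\le(3/2)^j\}$. As $\rho_n$ is eventually non-increasing, \eqref{rec} gives $A_{j+1}\le(1+\sqrt{2\rho_{n_j}})^2A_j$ for large $j$. We have
$$
\sqrt{\rho_n}\le C\big(\omega(\phi_{\lceil n^{1/4}\rceil})^{1/4}+n^{-1/8}\big),
$$
so \eqref{T} and Cauchy condensation give $\sum_j\sqrt{\rho_{n_j}}<\infty$. Therefore $\sup_nK_n$ is bounded in terms of $(\phi_r)$ only.\qed

\subsection{Proof of Corollary \ref{cor}}\label{pfcor}
(1) By inner regularity we may take $A$ compact. On $B=\{d_T(\cdot,A)>t\}$ we can then choose measurably, within a countable set, a vector $\alpha(y)$ with $|\alpha(y)|\le1$ and $\alpha(y)\cdot\Delta(y,z)>t$ for all $z\in A$. Apply \eqref{tr} to $P(\cdot|B)$ and $P(\cdot|A)$. This gives $t^2\le2K^2\log(1/(P(A)P(B)))$.

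In the remaining cases, let $Q$ be $P$ conditioned on the one-sided deviation event, and let $H=H(Q|P)$. It suffices to bound the mean deviation under $Q$ by the announced expression, with $H$ in place of $x$.

(2) Take for $\alpha(y)$ the absolute values of the coordinates of a subgradient of norm at most $1$. Then \eqref{use}, applied in both directions, gives $|QF-PF|\le K\sqrt H$.

(3) For $h\ge0$ let $U_h(y)=\sum h(y_i)$. The weight $\alpha_i(y)=h(y_i)$ gives
$$
QU_h-PU_h\le K\sqrt{H\,QU_{h^2}},\qquad PU_h-QU_h\le K\sqrt{H\,PU_{h^2}}.
$$
With $h=f_+^2$, for which $h^2\le h$, the first bound yields $(QU_{f_+^2})^{1/2}\le(PU_{f_+^2})^{1/2}+K\sqrt H$. Now use the first bound with $h=f_+$ and the second with $h=f_-$. We obtain $QS-PS\le K\sqrt{2vH}+K^2H$.

(4) Take $\alpha_i(y)=f_y(y_i)$, where $f_y$ attains the maximum at $y$. Then $|\alpha|^2\le Z$, so $QZ-PZ\le K\sqrt{H\,QZ}$. This implies $QZ-PZ\le K\sqrt{H\,PZ}+K^2H$.\qed

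\subsection{Proof of Proposition \ref{chain}}\label{pfchain}
Consider two pasts which share their last $\ell$ symbols. By the chain rule, the laws of the entire futures have relative entropy at most $\tau_\ell^2$. By Pinsker's inequality they are within $\tau_\ell$ in total variation.

Let $\Phi(k)$ be the supremum, over all pairs of pasts up to time $0$, of the distance between the laws of $(X_t)_{t>k}$. Pinsker's inequality and the Bretagnolle--Huber inequality $1-\|Q-R\|\ge e^{-H(Q|R)}/2$ give $\Phi(0)\le\theta$. Couple the first $\ell$ steps maximally, and distinguish whether they agree. This gives $\Phi(k+\ell)\le\tau_\ell+\theta\,\Phi(k)$. Iterating, $\Phi(\ell^2)\le\tau_\ell/(1-\theta)+\theta^{\ell+1}$. We conclude with $\phi_r\le\Phi(r-1)\le\Phi(\ell^2)$.\qed

\subsection{Proof of Theorem \ref{thG}}\label{pfG}
Let $\mathcal X$ be finite and let $\mu$ be the law of the process. Write $\E_s$ and $\P_s$ for conditioning on $\mathcal M_s$, and let $c_I$ be the restriction of $c$ to $I$. To {\it freeze} the coordinates in $I$ means to replace them by a fixed letter. This changes a $c$-Lipschitz function by at most $\sum_{t\in I}c_t$.

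Fix $n=2^p$. Let $V$ be the smallest constant such that $\vv F\le V^2|c|^2$ for every $c$ and every $c$-Lipschitz function $F$ of at most $n$ consecutive coordinates. Clearly $V\le\sqrt n$. Choose $m$ with $\phi_m\le1/20$, and put $M=V+\sqrt m$ and $\psi(\theta)=\theta\sqrt{\log(e/\theta)}$. The function $\psi$ is increasing on $[0,1]$.

We first show that $M$ controls all the conditional tails. We then use this control to bound $V$ independently of $n$.

\begin{lemma}\label{tail}
If $F$ is a $c$-Lipschitz function of the coordinates in $(s,s+n]$, then a.s.
\begin{equation}\label{sg}
\P_s\big(|F-\E F|>uM|c|\big)\le16\,e^{-u^2/C}\quad\mbox{for all }u\ge0.
\end{equation}
If $F$ only depends on the coordinates in $(s+k,s+n]$, then
\begin{equation}\label{shift}
|\E_sF-\E F|\le CM|c|\,\psi(\phi_k),
\end{equation}
and the exceptional null set can be chosen independently of $F$ and $c$.
\end{lemma}
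\begin{proof}
We may assume $c\ne0$. Let $A=5M|c|$. Freezing the first $m$ coordinates changes $F$ by at most $\sqrt m\,|c|$. Chebyshev's inequality for the frozen function and the definition of $\phi_m$ give
\begin{equation}\label{cheb}
\P_s(|F-\E F|>A)\le1/25+1/20\le1/10 .
\end{equation}

We amplify this bound by a stopping argument of John--Nirenberg type, as in \cite{Pel} for sums. For $s\le t\le s+n$ put
$$
G_t=\int F(X_{s+1},\ldots,X_t,y_{t+1},\ldots,y_{s+n})\,d\mu(y).
$$
Then $G_s=\E F$, $G_{s+n}=F$ and $|G_t-G_{t-1}|\le c_t\le A$. Applying \eqref{cheb} to $F$ with its coordinates up to $t$ held fixed, we get $\P_t(|F-G_t|>A)\le1/10$.

Let $\sigma_0=s$, and let $\sigma_{i+1}$ be the first $t>\sigma_i$ such that $|G_t-G_{\sigma_i}|>2A$, with $\inf\emptyset=\infty$. If $\sigma_{i+1}<\infty$ and $|F-G_{\sigma_{i+1}}|\le A$, then $|F-G_{\sigma_i}|>A$. Hence, on $\{\sigma_i<\infty\}$,
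$$
\tfrac9{10}\,\P(\sigma_{i+1}<\infty\,|\,\mathcal M_{\sigma_i})\le\tfrac1{10}.
$$
It follows that $\P_s(|F-\E F|>3iA)\le\P_s(\sigma_i<\infty)\le9^{-i}$. With $L=15M$, this yields
\begin{equation}\label{expo}
\E_s\exp\big(|F-\E F|/(L|c|)\big)\le4 .
\end{equation}

Now let $\lambda>0$ and $q=\lambda L|c|$. Going from left to right, partition $(s,s+n]$ into maximal intervals $B$ with $\lambda L|c_B|\le1$ and singletons $\{t\}$ with $\lambda Lc_t>1$. The union $B'$ of two consecutive blocks satisfies $\lambda L|c_{B'}|>1$. So there are $N\le2q^2+1$ blocks.

Let $\pi$ be the product of the marginals of $\mu$ on the blocks. Integrating out the blocks from right to left gives $F-\pi F=\sum_{i=1}^N\zeta_i$. Given the earlier blocks, $\zeta_i$ is a $c$-Lipschitz function of the $i$-th block with zero mean under $\mu$. For a block of the first kind, \eqref{expo} bounds the conditional expectation of $e^{\lambda|\zeta_i|}$ by $4$. For a singleton of the second kind, $\lambda|\zeta_i|\le\lambda c_t\le(\lambda Lc_t)^2$. Hence
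$$
\E_se^{\lambda|F-\pi F|}\le4^Ne^{q^2}\le4e^{4q^2}.
$$
By Jensen's inequality the same bound holds for $e^{\lambda|\E F-\pi F|}$. Thus $\E_se^{\lambda|F-\E F|}\le16\exp(8\lambda^2L^2|c|^2)$, and Chernoff's bound gives \eqref{sg}.

For \eqref{shift}, the tail probabilities of $\pm(F-\E F)$ at level $uM|c|$ under $\P_s$ and under $\P$ differ by at most $\min(\phi_k,16e^{-u^2/C})$. Integrating over $u$ gives the bound. Both sides of \eqref{shift} are continuous in the finite dimensional parameter $(F,c)$, so a single null set suffices.
\end{proof}

For $1\le j\le p$, let $k_j=\lceil2^{j/4}\rceil$. For a weight $\gamma=(\gamma_t)_{1\le t\le2^j}$ put
$$
N_j(\gamma)^2=\sum_{t=1}^{2^j}\gamma_t^2\,(2^j/t)^{1/2}.
$$
Let $\eta_j(s)$ be the supremum of $|\E_sf-\E f|$ over the functions $f$ of the coordinates in $(s+k_j,s+2^j]$ which are Lipschitz with weight $\gamma_t$ at $s+t$, for some $\gamma$ with $N_j(\gamma)\le1$. By stationarity, the law of $\eta_j(s)$ does not depend on $s$. We write $\eta_j=\eta_j(0)$.

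\begin{lemma}\label{bessel}
For $1\le i\le p$ we have $\big(\sum_{j=i}^p\eta_j^2\big)^{1/2}\le CM\psi(\phi_{k_i})$ a.s.
\end{lemma}
\begin{proof}
Let $f_j$, with weight $\gamma^{(j)}$, be admissible for $\eta_j$, and let $\sum a_j^2\le1$. The function $f=\sum_{j=i}^pa_jf_j$ depends on the coordinates in $(k_i,n]$. It is $\gamma$-Lipschitz with $\gamma_t=\sum_{j:2^j\ge t}|a_j|\gamma_t^{(j)}$. Since $\sum_{j:2^j\ge t}(t/2^j)^{1/2}\le4$, the Cauchy--Schwarz inequality gives
$$
|\gamma|^2\le4\sum_ja_j^2N_j(\gamma^{(j)})^2\le4 .
$$
By \eqref{shift}, $\sum_ja_j(\E_0f_j-\E f_j)\le CM\psi(\phi_{k_i})$, simultaneously for all these choices. It remains to take the supremum over the $a_j$ and the $f_j$.
\end{proof}

We now bound $V$. Let $J=2^{l_0}$, where $l_0\ge3$ will be chosen in terms of $(\phi_r)$ only. If $p<J$, then $V\le2^{J/2}$, so we assume $p\ge J$. Let $F$ be $c$-Lipschitz on $(0,n]$ with $|c|\le1$, and extend $c$ by $0$. For $u\in\{0,\ldots,n-1\}$, bisect $I_0=(-u,2n-u]$ repeatedly, down to intervals of length $2^J$.

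To each resulting interval $I=(a,b]$ we attach a $c$-Lipschitz function $F_I$ of the coordinates up to $b$. We start from $F_{I_0}=F$. If $I$ has midpoint $s$ and halves $I^-=(a,s]$, $I^+=(s,b]$, we set
$$
F_{I^+}=F_I,\qquad F_{I^-}=\int F_I(\cdot,y_{s+1},\ldots,y_b)\,d\mu(y),\qquad e_I=\E_sF_I-F_{I^-}.
$$
Then $D_I=F_I-\E_aF_I$ satisfies $D_I=D_{I^-}+D_{I^+}+e_I-\E_ae_I$. Denoting by $|I|$ the length of $I$, we obtain
\begin{equation}\label{dec}
F-\E F=(\E_{-u}F-\E F)+\sum_{|I|=2^J}D_I+\sum_{j=J}^p\ \sum_{|I|=2^{j+1}}(e_I-\E_ae_I).
\end{equation}
Each sum over the intervals of a given length is a sum of martingale differences.

Freezing $k_J$ coordinates and using \eqref{shift}, we bound $|\E_0F-\E F|$, and hence the first term of \eqref{dec}, by $2\sqrt{k_J}+CM\psi(\phi_{k_J})$. For $|I|=2^J$ we have $|D_I|\le2^{J/2}|c_I|$, so the second term has $L^2$ norm at most $2^{J/2}$. For $|I|=2^{j+1}$ with midpoint $s$, freezing the $k_j$ coordinates which follow $s$ gives
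$$
|e_I|\le2\sum_{t=1}^{k_j}c_{s+t}+\eta_j(s)\,N_j\big((c_{s+t})_t\big).
$$

Now choose $u$ uniformly at random, independently of the process, and write $\E^u$ for the average over $u$. A given $s$ is the midpoint of an interval of length $2^{j+1}$ with probability at most $2^{-j}$. Therefore
\begin{align*}
\E^u\sum_{|I|=2^{j+1}}\Big(\sum_{t=1}^{k_j}c_{s+t}\Big)^2&\le2^{-j}k_j^2\le4\cdot2^{-j/2},\\
\E^u\sum_{|I|=2^{j+1}}N_j\big((c_{s+t})_t\big)^2&\le2^{-j}\sum_{t=1}^{2^j}(2^j/t)^{1/2}\le2 .
\end{align*}
The left hand side of \eqref{dec} does not depend on $u$. Taking $L^2$ norms with respect to both $u$ and the process, and then the supremum over $F$, we get
$$
V\le2\sqrt{k_J}+2^{J/2}+CM\psi(\phi_{k_J})+\sum_{j=J}^p\big(4\cdot2^{-j/4}+\sqrt2\,\|\eta_j\|_2\big).
$$

Group the indices $j$ into the blocks $[2^l,2^{l+1})$, and put $r_l=k_{2^l}=2^{2^{l-2}}$. By the Cauchy--Schwarz inequality and Lemma \ref{bessel}, the sum of $\|\eta_j\|_2$ over such a block is at most $CM2^{l/2}\psi(\phi_{r_l})$. Thus
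$$
V\le C2^{J/2}+C(V+\sqrt m)\sum_{l\ge l_0}2^{l/2}\psi(\phi_{r_l}).
$$
The series converges by \eqref{G}, because $\psi(\phi_r)$ is non-increasing and
$$
\sum_{r_{l-1}<r\le r_l}\frac1{r\sqrt{\log r}}\ge2^{l/2}/C.
$$
We choose $l_0$ so that the factor of $V+\sqrt m$ is at most $1/2$. As $V$ is finite, it follows that $V\le C2^{J/2}+\sqrt m$, whatever $n$.\\

By \eqref{sg}, the centered variable $F-\E F$ is subgaussian. That is, $\log\E e^{\lambda(F-\E F)}\le K^2\lambda^2|c|^2/4$ for all $\lambda$, with $K$ depending only on $(\phi_r)$. As in \cite{BG}, the entropy inequality gives $QF-PF\le K|c|\sqrt{H(Q|P)}$ for all $c$-Lipschitz $F$. The Kantorovich--Rubinstein duality turns this into the bound on $T_c(Q,P)$. Finally \eqref{mcd} follows from \eqref{use}, with $Q$ equal to $P$ conditioned on the deviation event.\qed

\subsection{Proof of Theorem \ref{thN}}\label{pfN}
Put $\delta_r=(\log(r+16))^{-1/2}(\log\log(r+16))^{-1}$. It suffices to construct, for any $\kappa,\epsilon\in(0,1)$, a stationary sequence with $|Y_t|\le6$ such that
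\begin{equation}\label{brick}
\phi_r\le\epsilon\,\delta_r\ \mbox{ for all }r,\qquad\liminf_{n\to\infty}n^{-1}\vv(Y_1+\cdots+Y_n)\ge(0.4/\kappa)^2.
\end{equation}
Indeed, take independent such sequences $Y^{(m)}$ with $\kappa=4^{-m}$ and $\epsilon=2^{-m}$, and let $X_t=\sum_{m\ge1}2^{-m}Y_t^{(m)}$. Total variation is subadditive on product measures, so $\phi_r\le\delta_r$ for $(X_t)$. Variances add up, so $n^{-1}\vv(X_1+\cdots+X_n)\to\infty$. This excludes \eqref{mcd}, and also \eqref{tr}, which implies \eqref{mcd}.\\

For $B>0$, let $h_B$ be an odd $C^1$ function with $0\le h_B'\le1$, $|h_B|\le2B$ and $h_B(u)=u$ on $[-B,B]$. Let $R_B(u)=u-h_B(u)$, so that $|R_B'(u)|\le\1_{|u|>B}$. Fix $B=10\kappa^{-2}$ and a small $\eta>0$.

The sequence $\bar\varepsilon_j=\eta/(j\log(j+1))$, $j\ge1$, is not summable. So there are numbers $0\le\varepsilon_j\le\bar\varepsilon_j$, finitely many of them non-zero, with $\sum\varepsilon_j=1-\kappa$. With $(\xi_t)$ iid standard Gaussian, consider the recursion
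$$
W_t=\xi_t+\sum_j\varepsilon_j2^{-j/2}h_B(U_{t,j}),\qquad U_{t,j}=2^{-j/2}\sum_{k=1}^{2^j}W_{t-k}.
$$
The drift is Lipschitz in $W_{t-k}$ with constant $a_k=\sum_{j:2^j\ge k}\varepsilon_j2^{-j}$, and $\sum a_k=1-\kappa<1$. Hence there is a stationary causal solution, see \cite{DW}. It is the $L^2$ limit, as $T\to\infty$, of the solutions started from $0$ at time $-T$, and its law is symmetric. We set $Y_t=h_3(W_t)$.\\

{\it The mixing rate.} Let $i(k)$ be the least $j\ge1$ with $2^j>k$. For two pasts which share their last $k$ values, the drifts differ by at most
$$
4B\sum_{j\ge i(k)}\varepsilon_j2^{-j/2}\le16B\,\bar\varepsilon_{i(k)}2^{-i(k)/2}.
$$
The entropy between the corresponding Gaussian kernels is half the square of this difference. At most $2^i$ values of $k$ satisfy $i(k)=i$. So Proposition \ref{chain} applies with
$$
\tau_\ell^2\le CB^2\sum_{i\ge i(\ell)}\bar\varepsilon_i^2\le C(B\eta\,\delta_\ell)^2.
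$$
For small $\eta$ we have $\theta\le CB\eta\le1/2$, and we obtain $\phi_r\le CB\eta\,\delta_r\le\epsilon\delta_r$. We also take $\eta$ so small that the drift is bounded by $1$.\\

{\it The variance.} Two solutions started from $0$ at time $-T$ satisfy
$$
|W_t-W_t'|\le|\xi_t-\xi_t'|+\sum_ka_k|W_{t-k}-W'_{t-k}|.
$$
So the map $\xi\mapsto W$ is $\kappa^{-1}$-Lipschitz for the Euclidean norms. We apply the Gaussian Poincar\'e inequality and let $T\to\infty$. For any $C^1$ function $G$ of finitely many coordinates with bounded gradient, this gives
\begin{equation}\label{poinc}
\vv G(W)\le\kappa^{-2}\,\E|\nabla G(W)|^2 .
\end{equation}
In particular $\P(|U_{t,j}|>B)\le\kappa^{-2}B^{-2}$.

The function $G_j=2^{-j/2}\sum_{t=1}^nR_B(U_{t,j})$ is centered by symmetry. By the Cauchy--Schwarz inequality, $|\nabla G_j|^2\le\sum_{t=1}^n\1_{|U_{t,j}|>B}$. Hence \eqref{poinc} gives $\|G_j\|_2\le\kappa^{-2}B^{-1}\sqrt n=\sqrt n/10$. Summing the recursion over $t$, we get
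$$
\sum_{t=1}^n\Big(W_t-\sum_ka_kW_{t-k}\Big)=\sum_{t=1}^n\xi_t-\sum_j\varepsilon_jG_j .
$$
The right hand side has $L^2$ norm at least $0.9\sqrt n$. The left hand side equals $\kappa\sum_{t=1}^nW_t$, up to boundary terms which are bounded in $L^2$ uniformly in $n$. So
$$
\liminf_{n\to\infty} n^{-1/2}\Big\|\sum_{t=1}^nW_t\Big\|_2\ge0.9/\kappa.
$$
Finally $W_t-Y_t=R_3(W_t)$ and $\P(|W_t|>3)\le\P(|\xi_t|>2)\le1/4$. By \eqref{poinc}, $\|\sum_{t=1}^n(W_t-Y_t)\|_2\le0.5\sqrt n/\kappa$. As $Y_t$ is centered, this proves \eqref{brick}.\qed

\end{document}
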